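\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[lemma]{Example}

\title{Multiaffine polynomials and uniqueness\\ of dimer Gibbs measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study domino tilings of $\ZZ^d$ in every dimension. We show that each
mean current in the interior of the allowed range belongs to exactly one
ergodic Gibbs measure, and that this measure has trivial tail. In
particular, the measure of maximal entropy is unique. For $d=3$ this
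answers a question of Chandgotia, Sheffield and Wolfram. The same holds
for ice models, and for vertex models whose weights are positive
Pl\"ucker coordinates. The proof encodes phases as multiaffine
polynomials, and derives a quadratic relation among them which has only
trivial solutions.
\end{abstract}

\section{Introduction}

A \emph{domino tiling} of $\ZZ^d$ is a perfect matching of the
nearest-neighbour graph. A probability measure on tilings is \emph{Gibbs}
if, given the dominoes not contained in a finite set of vertices, the
remaining ones are uniformly distributed. The words \emph{invariant} and
\emph{ergodic} refer to translations with even coordinate sum. The
\emph{current} of an invariant measure is the expected unit vector from
the origin to its partner. It lies in the cross-polytope $\|s\|_1\le1$.

For $d=2$ the ergodic Gibbs measures are well understood. Burton and
Pemantle \cite{BP} described the measure of maximal entropy, Sheffield
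\cite{Sh} proved uniqueness for every interior current, and Kenyon,
Okounkov and Sheffield \cite{KOS} found the full phase diagram. These
works rely on determinants and on monotonicity of height functions, and
neither is available for $d\ge3$. For $d=3$, Chandgotia, Sheffield and
Wolfram \cite{CSW} proved that an ergodic Gibbs measure exists for each
interior current, that all such measures have the same entropy, and that
this entropy is a strictly concave function of the current. They left
uniqueness as an open problem. To our knowledge it has remained open for
every $d\ge3$, even at current zero. Our first theorem settles it.

\begin{theorem}\label{thm:dimer}
Let $d\ge2$ and $\|s\|_1<1$. There is exactly one ergodic Gibbs measure
$\mu_s$ on domino tilings of $\ZZ^d$ with current $s$, and it has trivial
tail. The measure $\mu_0$ is the only invariant measure of maximal
entropy, and the uniform measures on tilings of $(\ZZ/2n\ZZ)^d$ converge
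to it.
\end{theorem}

We deduce this from a theorem about vertex models. Fix $d\ge2$ and a
subgroup $\Gamma\subset\ZZ^d$ of finite index; invariance and ergodicity
will refer to $\Gamma$. To each vertex $v$ attach, $\Gamma$-periodically,
a homogeneous multiaffine polynomial
\[
 f_v=\sum_{|I|=k_v}w_v(I)\,x^I,\qquad w_v(I)>0,\qquad
 x^I=\prod_{e\in I}x_e,
\]
where $I$ ranges over sets of edges at $v$. A \emph{configuration}
$\omega$ is an orientation of $\ZZ^d$ in which each $v$ has $k_v$
outgoing edges. Its weight $w_\Lambda(\omega)$ in a finite vertex set
$\Lambda$ is the product over $v\in\Lambda$ of $w_v$, evaluated at the
outgoing edges. An edge is \emph{inside} $\Lambda$ if both ends are in
$\Lambda$, and \emph{meets} $\Lambda$ if at least one is. Let
$\gamma_\Lambda^\omega$ be the law obtained by resampling the edges
inside $\Lambda$ with probability proportional to $w_\Lambda$, and let
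$Z_\Lambda(\omega)$ be the normalizing constant. A measure is
\emph{Gibbs} if all these resamplings preserve it.

Let $j_\omega(v)$ be the sum of the unit vectors along the outgoing edges
at $v$. The \emph{current} of an invariant measure $\mu$ is the
expectation of $j_\omega(v)$, averaged over $v\in\ZZ^d/\Gamma$. The
currents form a convex set $\cN$, with interior $\cN^\circ$. We assume
throughout that some invariant measure gives every edge both orientations
with positive probability. With $B_n=\{-n,\dots,n\}^d$, put
\[
 \cF(\mu)=\lim_{n\to\infty}|B_n|^{-1}
 \big(H_n(\mu)+\mu[\log w_{B_n}]\big),
\]
where $H_n$ is the Shannon entropy of the edges meeting $B_n$. Let
$\sigma(s)$ be the maximum of $\cF$ over invariant measures of current
$s$. Domino tilings are the case where all weights are $1$, with $k_v=1$
at even vertices and $k_v=2d-1$ at odd ones. The dominoes are the edges
pointing from even to odd.

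Our hypothesis is quadratic in the weights. Let $f=\sum w(I)x^I$ be
homogeneous of degree $k$. For disjoint sets $C,D$ with $|C|+|D|/2=k$,
define the \emph{double}
\[
 f_{C,D}=\sum_{A\subset D,\ |A|=|D|/2}
 w(C\cup A)\,w\big(C\cup(D\setminus A)\big)\,x^A .
\]
Following McQuillan \cite{McQ}, call $f$ \emph{windable} if every double
can be written as
\begin{equation}\label{eq:wind}
 f_{C,D}=\sum_\pi W(C,\pi)\prod_{\{i,j\}\in\pi}(x_i+x_j),
 \qquad W(C,\pi)\ge0,
\end{equation}
where $\pi$ ranges over the partitions of $D$ into pairs.

\begin{theorem}\label{thm:main}
Suppose every $f_v$ is windable, and let $s\in\cN^\circ$. There is
exactly one ergodic Gibbs measure with current $s$. It has trivial tail,
and it is the only invariant measure of current $s$ with
$\cF=\sigma(s)$. Moreover, $\sigma$ is strictly concave on $\cN^\circ$.
\end{theorem}

Multiaffine polynomials also appear in Purbhoo \cite{Pur}. He reads Pl\"ucker
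coordinates as the coefficients of a multiaffine polynomial in commuting
variables, and shows that nonnegativity and the quadratic Pl\"ucker
relations force this polynomial to be \emph{stable}, that is, nonzero
when all variables lie in the upper half plane. Nonnegative Pl\"ucker
coordinates are the partition functions of planar dimer models (see
\cite{Lam}). Away from the plane the determinants are lost, but the
commutative polynomials remain, and we use them twice. At a single
vertex, Purbhoo's four-variable stability criterion and his factorization
into $2\times2$ blocks yield \eqref{eq:wind}. On the whole lattice,
\eqref{eq:wind} leads to a quadratic relation $g_1g_2=g_1'g_2'$ among the
multiaffine polynomials of four phases, which we solve by unique
factorization. Stability itself enters only in checking the local
hypothesis, which for dominoes is immediate.

Two of our tools appear in \cite{CSW} for dominoes in $\ZZ^3$. One is
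patching (Lemma~\ref{lem:patch}). The other is the exchange of infinite
paths between two samples (Lemmas~\ref{lem:flip} and~\ref{lem:mid}),
which descends from the cluster swapping of \cite{Sh}. We prove both in
the generality we need. The new steps are the quadratic relation and its
solution (Lemmas~\ref{lem:quad} and~\ref{lem:irr}), and the proof in
Proposition~\ref{prop:tail} that a single path cannot exchange two
phases.

In Section~\ref{sec:wind} we give criteria for windability. In
Section~\ref{sec:gibbs} we recall some facts about Gibbs measures, and
show that their polynomials are irreducible. The two theorems are proved
in Section~\ref{sec:strands}. Section~\ref{sec:more} describes further
examples and the limits of the method.

\section{Stability and windability}\label{sec:wind}

A double with $|D|\le2$ always has the form \eqref{eq:wind}. The first
real condition arises in four variables.

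\begin{example}\label{ex:four}
A double with $D=\{1,2,3,4\}$ has the form
\[
 p(x_1x_2+x_3x_4)+q(x_1x_3+x_2x_4)+r(x_1x_4+x_2x_3),
 \qquad p,q,r\ge0.
\]
By \cite[Example 2.2]{Pur}, it is stable if and only if
\[
 p^4+q^4+r^4-2p^2q^2-2q^2r^2-2p^2r^2\le0 .
\]
The left side is $-(p+q+r)(q+r-p)(p+r-q)(p+q-r)$, so stability means that
$p,q,r$ satisfy the triangle inequalities. Solving \eqref{eq:wind} gives
the three coefficients $(q+r-p)/2$, $(p+r-q)/2$ and $(p+q-r)/2$. Thus the
double has the form \eqref{eq:wind} exactly when it is stable.
\end{example}

\begin{proposition}\label{prop:wind}
A homogeneous multiaffine polynomial $f$ with positive coefficients is
windable in each of the following cases:
\begin{enumerate}
\item[(a)] its coefficients are all equal;
\item[(b)] for some order of the variables, its coefficients are the
maximal minors of a matrix;
\item[(c)] it has at most six variables, and all its doubles are stable.
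\end{enumerate}
\end{proposition}

Part (b) also follows from the positivity of Temperley--Lieb immanants
\cite{RS,Lam}. Only part (a) is needed for Theorem~\ref{thm:dimer}.

\begin{proof}
For (a), take $W(C,\pi)$ to be independent of the pairing $\pi$ of $D$.

For (b) we follow \cite[Section 3]{Pur}. By the Loewner--Whitney theorem,
$f$ is obtained from a monomial by applying totally nonnegative matrices
$\left(\begin{smallmatrix}a&c\\b&d\end{smallmatrix}\right)$ to pairs of
consecutive variables, through the action on the exterior algebra. Such a
step glues the two variables to the variables $y_1,y_2$ of
\[
 y_1y_2+ax_1y_2+bx_2y_2+cx_1y_1+dx_2y_1+(ad-bc)x_1x_2 .
\]
Gluing means multiplying, keeping the terms that contain exactly one
variable of each glued pair, and setting those variables to $1$. The
displayed polynomial is windable by Example~\ref{ex:four}, since $ad-bc$,
$ad$ and $bc$ satisfy the triangle inequalities. Gluing preserves
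windability, as in \cite{McQ}. Indeed, expand the doubles of both factors
by \eqref{eq:wind}, and concatenate pairs across the glued variables.
This gives a pairing of the unglued variables of $D$, with a factor $2$
for each closed loop.

For (c), only $|D|=6$ remains. View the double as a function $F\ge0$ on
the ten \emph{splits} of $D$ into two triples. For a function $y$ on
splits, let $Ty(\pi)$ be its sum over the four splits separating every
pair of $\pi$. By Farkas' lemma we must show that $Ty\ge0$ implies
$\langle y,F\rangle\ge0$. Let $y^{ij}$ be $1$ on splits separating $i$
from $j$, and $-1$ on the others. A real stable multiaffine polynomial
$g$ satisfies $\partial_ig\,\partial_jg\ge g\,\partial_i\partial_jg$ at
real points \cite{Br}. At $(1,\dots,1)$ this says that
$\langle y^{ij},F\rangle\ge0$.

By Sylvester's classical construction, the fifteen pairings are the edges
of a complete graph whose vertices are the six one-factorizations of
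$K_6$. Each split separates all pairs of exactly two pairings in each
one-factorization, so $Ty$ is an edge weighting of constant degree. If it
is nonnegative, half-integrality of the fractional matching polytope
makes it a nonnegative combination of the fifteen perfect matchings and
the ten pairs of disjoint triangles. These are respectively the
$\frac14Ty^{ij}$ and the images of the indicators of the splits. Finally,
$T$ is injective, since $T^*T$ has diagonal entries $6$ and other entries
$2$. So $y$ is a nonnegative combination of the $y^{ij}$ and the
indicators.
\end{proof}

\section{Gibbs measures}\label{sec:gibbs}

We use the following standard facts \cite{Ru,Ge}, valid for any periodic
model with a finite alphabet and nearest-neighbour constraints. The
functional $\cF$ is upper semicontinuous and affine, and is the average
of its values on ergodic components. Its maximum is
$\lim|B_n|^{-1}\log Z_n$, where $Z_n$ is the total weight of all
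orientations of the edges meeting $B_n$ that obey the rule at each vertex
of $B_n$. The maximizers are called \emph{equilibrium states}. By the
Lanford--Ruelle theorem they are Gibbs.

If $\mu$ is Gibbs, the weak limit
$\alpha_\omega=\lim_n\gamma^\omega_{B_n}$ exists almost surely. It is a
Gibbs measure, and is the conditional law of $\omega$ given the tail. We
call it the \emph{phase} of $\omega$. It is unaffected by changing
finitely many edges, and for invariant $\mu$ it almost surely commutes
with translations in $\Gamma$.

A \emph{fractional configuration} assigns numbers $\omega(u,v)\ge0$ to
ordered pairs of neighbours, with $\omega(u,v)+\omega(v,u)=1$ and
$\sum_v\omega(u,v)=k_u$. Configurations are the integer solutions. By
integrality of network flows, a fractional configuration with finitely
many non-integer values is an average of configurations sharing its
integer values. Put $j_\omega(u)=\sum_v(v-u)\omega(u,v)$, and say that
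$\omega$ \emph{has current} $s$ if
\[
 \lim_{L\to\infty}\limsup_{n\to\infty}\frac1{|B_n|}\sum_{z\in B_n}
 \Big|\frac1{|B_L|}\sum_{u\in z+B_L}j_\omega(u)-s\Big|=0 .
\]
By the ergodic theorem, this holds almost surely under an ergodic measure
of current $s$. If $s\in\cN^\circ$, some invariant measure of current $s$
gives every edge both orientations, as one sees by mixing with the
measure in our standing assumption. Its mean $\theta$ is a periodic
fractional configuration of current $s$, with $c\le\theta\le1-c$ for some
$c>0$.

\begin{lemma}\label{lem:patch}
Let $\omega,\eta$ be fractional configurations with the same current
$s\in\cN^\circ$, let $\eps>0$, and put $m=\lfloor(1+\eps)n\rfloor$. For
all large $n$, some fractional configuration equals $\eta$ on the edges
meeting $B_n$, and equals $\omega$ on the edges not inside $B_m$.
\end{lemma}

\begin{proof}
Write $\omega(U,U')$ for the sum of $\omega(u,v)$ over $u\in U$,
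$v\in U'$, and $\partial U$ for the edge boundary. For finite $U$, let
$b(U)$ be $\sum_{u\in U}k_u$ minus the number of edges inside $U$. Then
$b(U)=\xi(U,U^c)$ for every fractional configuration $\xi$. Taking
$\xi=\theta$ gives
\begin{equation}\label{eq:b}
 c|\partial U|\le b(U)\le(1-c)|\partial U| .
\end{equation}
Let $A=B_m\setminus B_n$, and for $U\subset A$ put
\[
 \Psi(U)=b(U)-\eta(U,B_n)-\omega(U,B_m^c).
\]
Then $\Psi(A)=\omega(A,B_n)-\eta(A,B_n)=0$. By the fractional form of
Hall's theorem, the required configuration exists if $\Psi\ge0$. Suppose
that this fails for infinitely many $n$, and let $U$ minimize $\Psi$.
Since $\Psi(U)<0$, \eqref{eq:b} gives $|\partial U|=O(n^{d-1})$.

Let $\psi$ be a difference of two fractional configurations. It is
antisymmetric and divergence-free. For a function $\chi$ on vertices,
write $\chi_{uv}=(\chi(u)+\chi(v))/2$ and
\[
 \Phi(\chi,\psi):=\sum_{u\in U,\,v\notin U}\chi_{uv}\psi(u,v)
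 =\frac12\sum_{u\in U}\sum_v(\chi(v)-\chi(u))\psi(u,v).
\]
Suppose the two configurations have the same current, and
$\chi(u)=\varphi(u/n)$ for a fixed smooth compactly supported $\varphi$.
Then
\begin{equation}\label{eq:small}
 \Phi(\chi,\psi)=\frac1{2n}\sum_{u\in U}\nabla\varphi(u/n)\cdot j_\psi(u)
 +O(n^{d-2})=o(n^{d-1}).
\end{equation}
Indeed, $1_U\nabla\varphi(\cdot/n)$ has total variation $O(n^{d-1})$. So
replacing $j_\psi(u)$ by its average over $u+B_L$ costs $O_L(n^{d-2})$,
and these averages are small in mean when $L$ is large.

If $0\le\chi\le1$, with $\chi=1$ on $B_{n+1}$ and $\chi=0$ off $B_{m-1}$,
put $\zeta=(1-\chi_{uv})\omega+\chi_{uv}\eta$. Then
$\zeta(U,U^c)=b(U)+\Phi(\chi,\eta-\omega)$, so
\begin{equation}\label{eq:zeta}
 \Psi(U)=\zeta(U,A\setminus U)-\Phi(\chi,\eta-\omega).
\end{equation}
Apply this with $\varphi$ supported in $\|x\|_\infty<1+\eps/3$. By
\eqref{eq:small}, the edges from $U$ to $A\setminus U$ beyond radius
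$(1+\eps/3)n$ have total $\omega$-value $o(n^{d-1})$. Next apply
\eqref{eq:small} to $\psi=\theta-\omega$, with $\varphi\ge0$ supported in
$1+\eps/3<\|x\|_\infty<1+\eps$. Since $\theta\ge c$, we find that only
$o(n^{d-1})$ edges of $\partial U$ lie within distance $\eps n/4$ of the
shell
\[
 \Sigma=B_{t+1}\setminus B_{t-1},\qquad t=\lfloor(1+2\eps/3)n\rfloor .
\]

On the other hand, take $\chi=1_{B_t}$ in \eqref{eq:zeta}. If $U$ missed
$\Sigma$, then $\Phi$ would vanish. If $U$ contained $\Sigma$, then
$\Phi$ would equal its value for the set $A$, namely $-\Psi(A)=0$. Both
cases contradict $\Psi(U)<0$. As $\Sigma$ is connected, some edge of
$\partial U$ has an end $z\in\Sigma$.

We finish with De Giorgi's density argument. For $1\le r\le\eps n/5$ let
$P_r=(z+B_r)\cap U$ and $Q_r=(z+B_r)\setminus U$. Write $e(\cdot,\cdot)$
for the number of edges between two sets. Comparing $U$ with
$U\setminus P_r$ and $U\cup Q_r$ gives $b(P_r)\le e(P_r,U\setminus P_r)$
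and $b(Q_r)\ge e(Q_r,U)$. By \eqref{eq:b},
\[
 c|\partial P_r|\le2d\,|P_{r+1}\setminus P_r|,\qquad
 c|\partial Q_r|\le2d\,|Q_{r+1}\setminus Q_r| .
\]
Both sets are nonempty, so the isoperimetric inequality
$|\partial P|\ge|P|^{1-1/d}$ gives $|P_r|,|Q_r|\ge c'r^d$. By the
relative isoperimetric inequality in a cube, at least $c''r^{d-1}$ edges
of $\partial U$ are inside $z+B_r$. For $r=\lfloor\eps n/5\rfloor$ this
is a contradiction.
\end{proof}

Let $\omega_e$ be $1$ if $e$ points in a positive coordinate direction,
and $0$ otherwise. We represent a measure $\alpha$ by the multiaffine
polynomials
\[
 g_n(\alpha)=\int\prod_{e\text{ meets }B_n}x_e^{\omega_e}\,d\alpha(\omega).
\]

\begin{lemma}\label{lem:irr}
Let $\alpha_1$ be a Gibbs measure, not necessarily invariant, under which
almost every configuration has a current in $\cN^\circ$. If
$\alpha_2,\alpha_1',\alpha_2'$ are probability measures with
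\begin{equation}\label{eq:quad}
 g_n(\alpha_1)\,g_n(\alpha_2)=g_n(\alpha_1')\,g_n(\alpha_2')
 \qquad\text{for all }n,
\end{equation}
then $(\alpha_1',\alpha_2')$ is $(\alpha_1,\alpha_2)$ or
$(\alpha_2,\alpha_1)$.
\end{lemma}

\begin{proof}
We claim that $g_n(\alpha_1)$ is irreducible and involves every variable.
The factors of a multiaffine polynomial use disjoint sets of variables.
So if the claim fails, the edges meeting $B_n$ split into nonempty sets
$E_1,E_2$ which are independent under $\alpha_1$. Some $v\in B_n$ has
incident edges $e_1\in E_1$ and $e_2\in E_2$. The numbers $N_i$ of
outgoing edges at $v$ in $E_i$ are independent and sum to $k_v$. Hence
$N_1$ is almost surely constant.

For almost every $\omega$, Lemma~\ref{lem:patch} gives a fractional
configuration equal to $\theta$ near $v$, and to $\omega$ outside a
finite box. Adding a small circulation around a simple cycle through
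$e_1$ and $e_2$ gives a second one, with a different value of $N_1$. Both
are averages of configurations that agree with $\omega$ outside the box.
So $N_1$ is not constant on these configurations. This contradicts the
Gibbs property and proves the claim.

Thus $g_n(\alpha_1)$ divides $g_n(\alpha_i')$ for some $i$. The quotient
has degree zero in every variable, and equals $1$ at $(1,\dots,1)$. So
these two polynomials are equal, and so are the other two. The same $i$
occurs for infinitely many $n$.
\end{proof}

\section{Strands}\label{sec:strands}

From now on each $f_v$ is windable, and we fix periodic coefficients
$W_v$ in \eqref{eq:wind}. Given two configurations, let $C_v$ and $D_v$
be the sets of edges at $v$ that are outgoing in both, and in exactly
one. A \emph{decorated pair} $(\omega_1,\omega_2,\pi)$ includes, at each
$v$, a pairing $\pi_v$ of $D_v$ with $W_v(C_v,\pi_v)>0$, in which every
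pair has exactly one edge outgoing in $\omega_1$. Its weight at $v$ is
$W_v(C_v,\pi_v)$. By \eqref{eq:wind}, summing over $\pi_v$ gives the
product of the weights of $\omega_1$ and $\omega_2$ at $v$.

The pairings link the edges where $\omega_1\ne\omega_2$ into closed or
doubly infinite trails, which we call \emph{strands}. Each is directed by
$\omega_1$. To \emph{reverse} a strand is to exchange $\omega_1$ and
$\omega_2$ along it. This preserves $\omega_1+\omega_2$, the pairings,
and the weight at every vertex.

Let $\omega_1,\omega_2$ be independent samples of equilibrium states
$\mu_1,\mu_2$. Choose the $\pi_v$ independently with probabilities
proportional to their weights, and call the result $X$. Reverse each
strand according to an independent fair coin, to obtain
$X'=(\omega_1',\omega_2',\pi)$. The joint law of $(X,X')$ is invariant.

\begin{lemma}\label{lem:flip}
The law of $X'$ is Gibbs for the model of decorated pairs, and the laws
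of $\omega_1'$ and $\omega_2'$ are equilibrium states.
\end{lemma}

\begin{proof}
For an invariant law on decorated pairs, $\cF$ is at most the sum of its
values on the two marginals, with equality for $X$. So the law of $X$ is
an equilibrium state of the decorated model. Now restrict to $B_n$.
Randomly reversing the closed strands inside $B_n$ is a doubly stochastic
operation, so it does not lower entropy. The remaining reversals in $B_n$
are specified by $O(n^{d-1})$ bits. Weights are unchanged, so the law of
$X'$ also maximizes $\cF$. Both claims follow.
\end{proof}

\begin{lemma}\label{lem:mid}
If $\mu_1,\mu_2$ are ergodic with currents $s_1,s_2$, then some ergodic
equilibrium state has current $(s_1+s_2)/2$.
\end{lemma}

\begin{proof}
For an edge $e$ on a strand, let $\vec e$ be its direction in $\omega_1$,
and let $\kappa_e=\pm1$ be the coin of the strand. Up to $O(n^{d-1})$,
the sum of $j_{\omega_1'}-j_{\omega_2'}$ over $B_n$ is
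$2\sum\kappa_e\vec e$, summed over strand edges inside $B_n$. We show
that this is $o(n^d)$ in $L^1$.

Passing to the next edge of a strand is an equivariant bijection. It
therefore preserves the finite measure describing $X$ as seen from a
strand edge. By Birkhoff's theorem, the forward and backward averages of
directions along the strand of $e$ converge to a common limit $V(e)$,
almost surely and in $L^1$. Replacing $\vec e$ by its average over $L$
steps changes our sum by $O(Ln^{d-1})$. So it suffices to consider
$\sum\kappa_eV(e)$. Its second moment is at most the expected number of
ordered pairs of edges inside $B_n$ on a common strand with $V\ne0$. Such
a strand has $O(n)=o(n^d)$ edges within distance $2n$ of any given one of
its edges. By bounded convergence the second moment is $o(n^{2d})$.

Since $\omega_1'+\omega_2'=\omega_1+\omega_2$, almost every ergodic
component of the law of $\omega_1'$ has current $(s_1+s_2)/2$.
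\end{proof}

Write $\alpha_i,\alpha_i'$ for the phases of $\omega_i,\omega_i'$. The
next lemma rests on the fact that the tail of a Markov field carries no
entropy; compare \cite{dHS}.

\begin{lemma}\label{lem:quad}
The relation \eqref{eq:quad} holds almost surely.
\end{lemma}

\begin{proof}
Let $F$ be the indicator of a finite pattern of $\omega_1+\omega_2$. Let
$a_R$ be its conditional expectation given $(\omega_1,\omega_2)$ on the
edges not inside $B_R$. By the Gibbs property $a_R$ is the expectation of
$F$ under $\gamma^{\omega_1}_{B_R}\otimes\gamma^{\omega_2}_{B_R}$, so
$a_R\to a:=(\alpha_1\otimes\alpha_2)[F]$. Define $a'_R$ and $a'$ in the
same way from the primed pair, using Lemma~\ref{lem:flip}. Corresponding
coefficients in \eqref{eq:quad} are of the form $a$ and $a'$, so we must
prove $a=a'$.

Fix $R$ so that $F$ depends only on edges inside $B_R$. Choose
$N\ge c_Rn^d$ points $z\in\Gamma\cap B_n$ with disjoint boxes $z+B_R$,
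and denote translation by $z$ with a superscript. Given
$(\omega_1,\omega_2)$ on the edges inside none of these boxes, the
variables $F^z-a_R^z$ are independent, centred and bounded by $1$.

Let $b_z$ be the conditional expectation of $F^z$ given the primed pair
on the edges not inside $B_{2n}$. The vector $(b_z)$ depends only on
boundary edges, so it takes at most $e^{O(n^{d-1})}$ values. Hoeffding's
inequality and a union bound over these values give
\[
 \EE\Big|\sum_zb_z(F^z-a_R^z)\Big|=O\big(\sqrt{Nn^{d-1}}\big)=o(N).
\]
Since $z+B_n\subset B_{2n}$, we have
$\|b_z-(a')^z\|_2\le\|a'_n-a'\|_2\to0$. By invariance,
$\EE[a'(F-a_R)]=0$, and hence $\EE[a'(F-a)]=0$. Also $\EE[a(F-a)]=0$,
because $a$ is a conditional expectation of $F$. Thus $a-a'$ is
orthogonal to $F-a$. Exchanging the roles of the two pairs, it is also
orthogonal to $F-a'$. It is therefore orthogonal to itself.
\end{proof}

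We also need to reverse part of a strand. Let $e,e'$ be distinct edges
inside a box $\Lambda$. Consider fillings of $\Lambda$ which obey the
rule at every vertex, but in which $e$ counts as outgoing at both ends,
and $e'$ as incoming at both ends. Let $Z_\Lambda^{ee'}(\omega)$ be their
total weight, with boundary condition $\omega$. The following is an
infinite-volume form of an injection of Kenyon, Randall and Sinclair
\cite{KRS}.

\begin{lemma}\label{lem:defect}
For every equilibrium state $\mu$,
\[
 \mu\big[Z_\Lambda^{ee'}/Z_\Lambda\big]\;
 \mu\big[Z_\Lambda^{e'e}/Z_\Lambda\big]\le1 .
\]
\end{lemma}

\begin{proof}
Put
$\rho=(Z_\Lambda^{ee'}/Z_\Lambda)(\omega_1)\,
(Z_\Lambda^{e'e}/Z_\Lambda)(\omega_2)$.
Pack $N\ge c_\Lambda n^d$ disjoint $\Gamma$-translates of $\Lambda$ into
$B_n$, with corresponding translates $\rho_1,\dots,\rho_N$. Let $\nu$ be
the probability measure on pairs in $B_n$ with weights
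$w_{B_n}(\omega_1)w_{B_n}(\omega_2)/Z_n^2$.

For $J\subset\{1,\dots,N\}$, the number $Z_n^2\,\nu[\prod_{i\in J}\rho_i]$
is at most the total weight of pairs having the prescribed defects in the
boxes indexed by $J$. Expand this weight by \eqref{eq:wind}. The two
members of the pair disagree at both ends of every defect edge, so
strands are still defined. Fix the pairings and the orientations on which
the two members agree. Each strand in $B_n$ can then be filled in at most
two ways with the prescribed defects, and in exactly two ways without
defects. All these fillings have the same weight. Hence
$\nu[\prod_{i\in J}\rho_i]\le1$, and
\[
 \nu\Big[\prod_i(1+\lambda\rho_i)\Big]\le(1+\lambda)^N
 \qquad(\lambda>0).
\]
As $\mu$ is an equilibrium state, the restriction of $\mu\otimes\mu$ has
relative entropy $o(n^d)$ with respect to $\nu$. The entropy inequality
gives
\[
 N\,(\mu\otimes\mu)[\log(1+\lambda\rho)]\le N\log(1+\lambda)+o(n^d).
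\]
Divide by $N\lambda$, let $n\to\infty$, and then let $\lambda\to0$.
\end{proof}

\begin{proposition}\label{prop:tail}
Let $\mu$ be an equilibrium state, almost all of whose ergodic components
have current in $\cN^\circ$. Then $\mu$ has trivial tail.
\end{proposition}

\begin{proof}
Take $\mu_1=\mu_2=\mu$. We first show that a nontrivial tail forces a
single strand to exchange two phases, and then rule this out.

\medskip\noindent\emph{Step 1: $X'$ has the same law as $X$.}
By Lemmas~\ref{lem:quad} and~\ref{lem:irr},
$\{\alpha_1',\alpha_2'\}=\{\alpha_1,\alpha_2\}$ almost surely. The law of
$(\omega_1',\omega_2')$ is $\EE[\alpha_1'\otimes\alpha_2']$. It is
symmetric, since reversing all strands exchanges the two configurations.
So it equals
\[
 \tfrac12\EE[\alpha_1\otimes\alpha_2+\alpha_2\otimes\alpha_1]
 =\mu\otimes\mu .
\]
By Lemma~\ref{lem:flip} the pairings also have the correct conditional
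law.

\medskip\noindent\emph{Step 2: pivotal strands.}
Let $\Theta_e$ reverse the strand through $e$, if there is one. Given
$X$, the pairs $X'$ and $\Theta_eX'$ have the same law. So $\Theta_e$
preserves the law of $X$, and almost surely preserves the unordered pair
of phases. Call a strand \emph{pivotal} if $\alpha_1\ne\alpha_2$ and
reversing it exchanges them. A pivotal strand is infinite.

Suppose that almost surely there is none. Given $X$, the phase
$\alpha_1'$ is then unaffected by changing any one coin, so it is almost
surely constant by the zero--one law. Since $\alpha_2'$ has the same
conditional law, $\alpha_1'=\alpha_2'$, and so $\alpha_1=\alpha_2$. These
are independent, hence deterministic, and the tail is trivial. We may
therefore assume that some edge $e_0$ lies on a pivotal strand with
probability $p>0$.

\medskip\noindent\emph{Step 3: a local test.}
Choose $\ell\ge1$ with $\ell\ZZ^d\subset\Gamma$, and let $z$ range over
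$\ell\ZZ^d$. We use parameters $r$, $\delta$, $R\ge\max(r,\ell)$ and $M$.
Write $\|\cdot\|_z$ for the total variation norm on the edges inside
$z+B_r$, and define
\[
 T_z(\omega)=1\big\{\|\gamma^\omega_{z+B_R}-\alpha_\omega\|_z>\delta\big\}.
\]
This depends only on the tail of $\omega$ and on the boundary edges of
$z+B_R$. Let $G(z,e)$ be the event that:
\begin{enumerate}
\item[(i)] $\alpha_1=\alpha_2$ or $\|\alpha_1-\alpha_2\|_z>2\delta$;
\item[(ii)] $T_z=0$ for both configurations of $X$, and both of
$\Theta_eX$;
\item[(iii)] any two edges meeting $z+B_{R+\ell}$ which lie on a common
strand are at most $M$ steps apart along it.
\end{enumerate}
Given $\eps>0$, choose $r$ and $\delta$, then $R$, then $M$, so that
$\PP(G(z,e))\ge1-\eps$. This holds for all $z$ and $e$ at once, because
translations and $\Theta_e$ preserve the law of $X$.

Suppose $G(z,e)$ holds and the strand through $e$ is pivotal. Let
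$\tilde\omega_1,\tilde\omega_2$ be the configurations of $\Theta_eX$.
Their phases are $\alpha_2,\alpha_1$, so (i) and (ii) give
\begin{equation}\label{eq:test}
 \|\gamma^{\omega_i}_{z+B_R}-\alpha_i\|_z\le\delta<
 \|\gamma^{\tilde\omega_i}_{z+B_R}-\alpha_i\|_z\qquad(i=1,2).
\end{equation}
In particular, the strand meets $z+B_R$.

\medskip\noindent\emph{Step 4: reversing a segment.}
Apply Step 3 with $\eps=p/6$, and let $N_0$ be the number of edges
meeting the resulting box $B_R$. Any three disjoint boxes $z+B_R$ are met
by a common pivotal strand with probability at least $p/2$. Hence there
are edges $e_1,e_2,e_3$, as far apart as we wish, for which the event
\[
 \cE=\{e_1,e_2,e_3\text{ lie in this order on a pivotal strand}\}
\]
has probability at least $c_0=p/(12N_0^3)$.

Choose an integer $K$ with $(4/3)^Kc_0>2$. Apply Step 3 again with
$\eps=c_03^{-K}/(6K)$, and use these new parameters from now on. Then
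choose $e_1,e_2,e_3$ far apart compared with $R+\ell+M$.

On $\cE$, reverse the segment of the strand from the midpoint of $e_1$ to
the midpoint of $e_3$. This gives $\omega_1^*$ and $\omega_2^*$, with
defects of the types counted by $Z^{e_1e_3}$ and $Z^{e_3e_1}$
respectively. Their tails are those of $\omega_1$ and $\omega_2$. Let
$Y_z$ be the indicator that the segment meets $z+B_R$.

Let $z_0\in\ell\ZZ^d$ be a point nearest to $e_2$. Among the $2d\ge4$
coordinate rays from $z_0$, each of $e_1,e_3$ is close to at most one. So
some ray stays at distance more than $R+\ell+M+2$ from both. Let $z$ be
on this ray, and suppose $\cE\cap G(z,e_1)$ holds. By (iii), the segment
contains all or none of the edges of the strand that meet
$z+B_{R+\ell}$. With \eqref{eq:test} this gives
\begin{equation}\label{eq:read}
 T_z(\omega_1^*)=T_z(\omega_2^*)=Y_z .
\end{equation}
If $z'$ is the next point of $\ell\ZZ^d$ on the ray and $G(z',e_1)$ also
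holds, the strand meets both boxes, and so $Y_z=Y_{z'}$.

\medskip\noindent\emph{Step 5: the contradiction.}
Let $\cE'\subset\cE$ have probability $q\ge c_03^{-K}$. Along the ray,
$\PP(\cE',Y_z=1)$ starts at $q$, and tends to $0$ because the segment is
finite. It changes by at most $2\eps\le q/3$ at each step. So some $Y_z$
splits $\cE'$ into two events of probability at least $q/3$. Repeating
this gives a binary decision tree of depth $K$, whose leaves $\tau$
divide $\cE$ into events $\cE_\tau$ of probability at least $c_03^{-K}$.

Choose a box $\Lambda$ so that, outside an event of probability $\eps$,
all edges of the segment are inside $\Lambda$. Remove from $\cE_\tau$
this exceptional event, and the failures of $G(z,e_1)$ at the $K$ points
queried on the way to $\tau$. What remains is an event $\cE_\tau^\circ$
of probability at least $c_03^{-K}/2$.

Define a finite measure $m_1$ as follows. Sample the edges not inside
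$\Lambda$ from $\mu$, and give mass $w_\Lambda/Z_\Lambda(\omega)$ to each
filling counted by $Z^{e_1e_3}_\Lambda(\omega)$. Define $m_2$ likewise
from $Z^{e_3e_1}_\Lambda$. Let $A_\tau$ be the set of such fillings, with
their exteriors, that reach $\tau$ when the queries are answered by
$T_z$. These sets are disjoint. By \eqref{eq:read}, both $\omega_1^*$ and
$\omega_2^*$ lie in $A_\tau$ on $\cE_\tau^\circ$.

Reversing the segment preserves weights. It is injective on decorated
pairs, since the strand is not closed and so the pairings determine the
segment. By the Gibbs property, \eqref{eq:wind}, and the independence of
$\omega_1$ and $\omega_2$,
\[
 \PP(\cE_\tau^\circ)\le m_1(A_\tau)\,m_2(A_\tau).
\]
By Lemma~\ref{lem:defect} the total masses of $m_1$ and $m_2$ have
product at most $1$. The Cauchy--Schwarz inequality now gives
\[
 2^K\sqrt{c_03^{-K}/2}\le\sum_\tau\sqrt{m_1(A_\tau)\,m_2(A_\tau)}\le1,
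\]
contrary to the choice of $K$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Since $\sigma$ is concave and $s\in\cN^\circ$, there is a vector $h$ such
that $s$ maximizes $\sigma(t)+h\cdot t$. In each $f_v$, multiply the
variable of the edge $vu$ by $e^{h\cdot(u-v)}$. This multiplies each
double by a positive constant, and leaves the kernels $\gamma_\Lambda$
unchanged. It adds $h\cdot t$ to $\cF$ for measures of current $t$. So we
may assume that the maximizers at current $s$ are equilibrium states.

Let $S$ be the set of currents of ergodic equilibrium states. Its closed
convex hull contains $s$. By Lemma~\ref{lem:mid} it is closed under
midpoints, so it is dense in that hull and meets $\cN^\circ$. There is
only one ergodic equilibrium state with current in $\cN^\circ$, because
the average of two different ones would violate
Proposition~\ref{prop:tail}. The midpoint of a point of $\cN^\circ$ and a
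point of $\cN$ lies in $\cN^\circ$, so $S$ is a single point, which must
be $s$. Thus there is exactly one equilibrium state $\mu_s$, and it has
trivial tail. In particular, a supporting hyperplane of $\sigma$ at $s$
touches the graph nowhere else, which is strict concavity.

It remains to show that every ergodic Gibbs measure $\mu$ of current $s$
has $\cF(\mu)\ge\sigma(s)$. Fix $0<\eps<1$, and let
$m=\lfloor(1+\eps)n\rfloor$. Conditioning lowers entropy, so the Gibbs
property gives
\[
 H_m(\mu)+\mu[\log w_{B_m}]\ge\mu[\log Z_{B_m}].
\]
Let $A(\omega)$ be the set of patterns on the edges meeting $B_n$ which
extend to a configuration agreeing with $\omega$ on the edges not inside
$B_m$. By Lemma~\ref{lem:patch} and integrality, $\mu_s(A(\omega))\to1$
for $\mu$-almost every $\omega$. Conditioning $\mu_s$ on $A(\omega)$
therefore changes its entropy and mean log-weight in $B_n$ by $o(n^d)$.
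So the total weight of $A(\omega)$ is at least
$\exp(|B_n|\sigma(s)-o(n^d))$, and
\[
 \log Z_{B_m}(\omega)\ge|B_n|\sigma(s)-O(\eps n^d)-o(n^d).
\]
Since $n^{-d}\log Z_{B_m}(\omega)$ is uniformly bounded below, Fatou's
lemma gives $\cF(\mu)\ge\sigma(s)-O(\eps)$. Letting $\eps\to0$ shows that
$\mu=\mu_s$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dimer}]
The vertex polynomials are windable by Proposition~\ref{prop:wind}(a).
The $2d$ tilings in which all even vertices are matched in the same
direction show that $\cN$ is the cross-polytope, and that our standing
assumption holds. Theorem~\ref{thm:main} gives the first claim. Here
$\cF$ is the entropy per vertex. The concave function $\sigma$ is even,
and strictly concave near $0$, so its only maximum is at $0$. This gives
the second claim.

A cube of side $n$ has at least $\exp(n^d\sigma(0)-o(n^d))$ coverings by
dominoes which may protrude. A fraction $e^{-O(n^{d-1})}$ of them have
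the same protruding dominoes. Reflect these dominoes through the faces,
and fill the $2^d$ resulting cubes independently. This gives at least
$\exp((2n)^d\sigma(0)-o(n^d))$ tilings of the torus. By subadditivity of
entropy, every limit point of the uniform measures has entropy at least
$\sigma(0)$, and so equals $\mu_0$.
\end{proof}

\section{Further remarks}\label{sec:more}

By Proposition~\ref{prop:wind}(a), Theorem~\ref{thm:main} applies to the
ice model on $\ZZ^d$, where $k_v=d$ and $\cN=[-1,1]^d$. It also applies
to $k$-regular spanning subgraphs for $0<k<2d$. Since polynomials of
degree $1$ or $2d-1$ in $2d$ variables have only doubles with $|D|\le2$,
it covers dominoes with arbitrary positive periodic edge weights. In all
these cases $\Gamma$ may be replaced by any subgroup of finite index, so
no periodic symmetry breaking occurs at an interior current.

For the six-vertex model with weights $a,b,c$, Example~\ref{ex:four}
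shows that the theorem applies when $a^2,b^2,c^2$ satisfy the triangle
inequalities. The same region appears in the sampling algorithm of Cai,
Liu and Lu \cite{CLL}. It includes $a=b=1$ with $0<c<1$, where the
monotonicity used in \cite{Sh} fails. The vertex polynomial itself is
stable on the larger region where $a,b,c$ satisfy the triangle
inequalities. Our proof does not cover all of that region.

Finally, tail triviality implies that correlations between distant
dominoes tend to zero, but the argument gives no rate. It also says
nothing about currents on the boundary of $\cN$, where
Lemma~\ref{lem:irr} does not apply.

\end{document}
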